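\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{{\rm loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Flame propagation and rectifiability]{The reaction measure in the singular limit of flame propagation is rectifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be any locally uniform limit, as $\ve\to0$, of solutions of the combustion equation $\Delta u_\ve-\partial_tu_\ve=\beta_\ve(u_\ve)$ in $n\geq2$ space dimensions. With no assumption of sign or nondegeneracy, we show that at almost every time the measure $\Delta u-\partial_tu$ is $(n-1)$-rectifiable, and we compute it. In particular, the measure of vanishing density left undetermined by Weiss in 2003 is zero.
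\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{We} Weiss determined the equation satisfied by the high activation energy limits of the basic model of flame propagation, up to one unknown term: a measure whose $(n-1)$-dimensional density vanishes. Here we show that this term is zero in every dimension. The argument is local, and it also covers solutions that change sign.

Fix a Lipschitz function $\beta$ which is positive on $(0,1)$, vanishes elsewhere and has integral $1/2$. Set $\beta_\ve(s)=\ve^{-1}\beta(s/\ve)$. We call $u$ a \emph{limit solution} in an open set $\DD\subset\R^n\times\R$ if it is the locally uniform limit, along some sequence $\ve\to0$, of classical solutions of
\begin{equation}\label{eqflame}
\Delta u_\ve-\partial_tu_\ve=\beta_\ve(u_\ve)\qquad\text{in }\DD.
\end{equation}
The reaction terms $\beta_\ve(u_\ve)$ then converge weakly to $\Delta u-\partial_tu$, which we call the reaction measure.

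For a function $u$ of the space variable, let $R(u)$ be the set of points $x$ such that
\begin{equation}\label{eqR}
u(x+y)=\sqrt{1+\theta^2}\,(y\cdot\nu)_+-\theta\,(y\cdot\nu)_-+o(|y|)
\end{equation}
for some unit vector $\nu$ and some $\theta\geq0$. Here $s_\pm=\max(\pm s,0)$. Let $\Sigma(u)$ be the set of points $x$ such that
\begin{equation}\label{eqS}
u(x+y)=\theta\,|y\cdot\nu|+o(|y|)
\end{equation}
for some unit vector $\nu$ and some $\theta>0$. These are the points of a single flame front and of a double one, respectively. We prove the following theorem.

\begin{theorem}\label{teo1}
Let $n\geq2$ and let $u$ be a limit solution in $\DD\subset\R^n\times\R$. For almost every $t$, the sets $R_t=R(u(\cdot,t))$ and $\Sigma_t=\Sigma(u(\cdot,t))$ are countably $(n-1)$-rectifiable, $R_t$ has locally finite $\HH^{n-1}$ measure, and
\begin{equation}\label{eqmain}
\Delta u(\cdot,t)-\partial_tu(\cdot,t)=\bigl(\sqrt{1+\theta^2}-\theta\bigr)\,\HH^{n-1}|_{R_t}+2\theta\,\HH^{n-1}|_{\Sigma_t}.
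\end{equation}
Moreover, at $\HH^{n-1}$-almost every $x\in R_t\cup\Sigma_t$, the expansion \eqref{eqR} or \eqref{eqS} holds for $u(x+y,t+s)$, with error $o(|y|+|s|^{1/2})$.
\end{theorem}

When $u\geq0$ we have $\theta=0$ on $R_t$, so the first term of \eqref{eqmain} is just $\HH^{n-1}|_{R_t}$.

Formally, a limit solution is caloric away from its zero set and satisfies $|\nabla u_+|^2-|\nabla u_-|^2=1$ on the free boundary. For minimizers of the one-phase stationary problem, Alt and Caffarelli \cite{AC} justified this by proving that the solution grows at least linearly away from the free boundary. Limit solutions need not have such growth. Their study was begun by Berestycki, Caffarelli and Nirenberg \cite{BCN} in the elliptic case and by Caffarelli and V\'azquez \cite{CV} in the parabolic case. For solutions that change sign, Caffarelli \cite{Ca} and Caffarelli, Lederman and Wolanski \cite{CLW1}, \cite{CLW2} obtained uniform Lipschitz bounds, and the last two papers verify the free boundary condition under additional hypotheses. Andersson and Weiss \cite{AW} proved that flat free boundaries of nonnegative limit solutions are regular.

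The two results closest to ours are \cite{We} and \cite{KW}. In \cite{We}, formula \eqref{eqmain} is obtained for nonnegative solutions of the Cauchy problem, with an additional measure $\lambda(t)$ on the right hand side. This measure lives on the degenerate points, where $u$ vanishes faster than linearly. Whether it can be nonzero is a question about harmonic measure. For $n=2$, Jerison and Weiss excluded it by means of Wolff's theorem \cite{Wo1}; see the introduction of \cite{KW}. For $n\geq3$ no such general theorem exists, since harmonic measure may have dimension larger than $n-1$ \cite{Wo2}. Kriventsov and Weiss \cite{KW} settled the question for nonnegative solutions \emph{independent of time}, using a frequency formula and the Naber--Valtorta method. To our knowledge, the original time-dependent question has remained open for $n\geq3$.

Theorem \ref{teo1} answers it. The only information about $\partial_tu$ that we need for \eqref{eqmain} is that it belongs to $L^2$. So we actually prove an elliptic statement, Proposition \ref{propfix}, which allows two phases and an arbitrary $L^2$ right hand side.

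We remark that neither term of \eqref{eqmain} can be dropped. Rescaled solutions of $U''=\beta(U)$ produce the profile \eqref{eqR} for every $\theta\geq0$, and the profile \eqref{eqS} for every $0<\theta<1$. We also stress that our theorem concerns the reaction measure. In the stationary one-phase case, \cite{KW} shows in addition that the whole topological free boundary has locally finite $\HH^{n-1}$ measure. We do not prove a time-dependent version of that statement.

We use the theorem of Hofmann, Martell, Mayboroda, Tolsa and Volberg \cite{HMMTV} on the rectifiability of harmonic measure, published as part of \cite{AHM3TV}. They integrate by parts to bound a smoothly truncated Riesz transform of harmonic measure by the mean of the Green function divided by the radius, which needs no hypothesis on the boundary. Rectifiability then follows from \cite{NToV}. We let $|u(\cdot,t)|$ play the role of the Green function. Their theorem disposes of the points of positive density. At degenerate points we use a similar estimate instead, with a truncation that varies from point to point, in the manner of the suppressed kernels of Nazarov, Treil and Volberg. A second integration by parts, of a type used by Lewis and Vogel \cite{LV} and in \cite{HLMN}, then shows that these points carry no mass.

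To apply the estimate after rescaling, we need the mean slope of $u$ to be almost monotone in the radius. This is Lemma \ref{lemweiss}, a version with an error term of the frequency bound of \cite{We}, \cite{KW}. Lemma \ref{lemnull} says that almost monotonicity is incompatible with vanishing density. For harmonic measure, this phenomenon underlies the dimension drop theorem of Azzam \cite{Az} and is the subject of a recent paper of Lloret and Tolsa \cite{LT}. We claim no priority for it, but we give a direct proof of the form that we need.

\section{Preliminaries}

We write $B_r=B(0,r)$. Unless otherwise indicated, $C$ and $c$ depend only on $n$. For a Radon measure $\mu$ in an open subset of $\R^n$ we set
$$\Theta(x,r)=\frac{\mu(B(x,r))}{r^{n-1}},\qquad \Theta^*(x)=\limsup_{r\to0}\Theta(x,r).$$
We say that $\mu$ is rectifiable if $\mu\ll\HH^{n-1}$ and $\mu$ is carried by countably many rotated Lipschitz graphs. The next lemma is standard; see \cite[Chapters 2 and 6]{Ma}.

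\begin{lemma}\label{lemdens}
Let $\mu$ be a Radon measure.
\begin{enumerate}[\rm(a)]
\item For $\mu$-a.e.\ $x$ we have $\liminf_{r\to0}r^{-n}\mu(B(x,r))>0$. If $\tau$ is a Radon measure with $\tau\perp\mu$, then $\tau(B(x,r))=o(\mu(B(x,r)))$ for $\mu$-a.e.\ $x$.
\item We have $\mu\ll\HH^{n-1}$ on $\{\Theta^*<\infty\}$. The set $\{\Theta^*>0\}$ has $\sigma$-finite $\HH^{n-1}$ measure, and $\HH^{n-1}\ll\mu$ on it. If $\HH^{n-1}(E)<\infty$, then $\mu(E\cap\{\Theta^*=0\})=0$.
\item If $g\in L^1_\loc$, then $\int_{B(x,r)}|g|=o(r^{n-1})$ for $\HH^{n-1}$-a.e.\ $x$.
\end{enumerate}
\end{lemma}

If $v$ is continuous and $\Delta v$ is a signed Radon measure, Jensen's formula reads
\begin{equation}\label{eqjensen}
\fint_{\partial B(x,r)}v-v(x)=c_n\lim_{\delta\to0}\int_\delta^r\frac{\Delta v(B(x,s))}{s^{n-1}}\,ds,\qquad c_n>0.
\end{equation}
Suppose that $u_j\to u$ uniformly, that $\nabla u_j$ is uniformly bounded, and that $\Delta u_j$ has locally bounded mass. Then $\nabla u_j\to\nabla u$ in $L^2_\loc$, because for every test function $\phi$
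\begin{equation}\label{eqstrong}
\int\phi\,\nabla u_j\cdot\nabla(u_j-u)=-\int(u_j-u)\,\dv(\phi\nabla u_j)\longrightarrow0.
\end{equation}

Apart from textbook material, we use two theorems.

\begin{theorem}[\cite{HMMTV}, {\cite[Theorem 1.1]{AHM3TV}}]\label{teohm}
Let $\Omega\subsetneq\R^n$, $n\geq2$, be open and connected, with harmonic measure $\omega$. If $E\subset\partial\Omega$ is a Borel set with $\HH^{n-1}(E)<\infty$ and $\omega|_E\ll\HH^{n-1}$, then $\omega|_E$ is rectifiable.
\end{theorem}

\begin{theorem}[\cite{Ca}, \cite{CLW1}]\label{teolip}
Let $u_\ve$ be uniformly bounded solutions of \eqref{eqflame}. On every compact subset of $\DD$ there is a constant $L$, independent of small $\ve$, such that
$$|u_\ve(x,t)-u_\ve(y,s)|\leq L\bigl(|x-y|+|t-s|^{1/2}\bigr).$$
\end{theorem}

\section{Proof of Theorem \ref{teo1} at a fixed time}\label{secfix}

In this section we treat the elliptic problem solved by almost every time slice of a limit solution. Let $D\subset\R^n$ be open. We consider a locally Lipschitz function $u$, a function $f\in L^2_\loc(D)$ and a measurable function $\chi:D\to\{0,1\}$ with the following properties.
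\begin{enumerate}[(S1)]
\item $\Delta u\geq f$ in $D$, $\Delta u=f$ in $\{u\neq0\}$, and $f=0$ a.e.\ in $\{u=0\}$.
\item $\chi=1$ a.e.\ in $\{u>0\}$, and $\chi=0$ a.e.\ in $\{u<0\}$.
\item For every $\xi\in C_c^\infty(D;\R^n)$,
$$\int\bigl(|\nabla u|^2+\chi\bigr)\dv\xi-2\,\nabla u\cdot D\xi\,\nabla u=2\int f\,\xi\cdot\nabla u.$$
\end{enumerate}

\begin{propo}\label{propfix}
Let $n\geq2$ and assume {\rm(S1)--(S3)}. Then $R(u)$ and $\Sigma(u)$ are countably $(n-1)$-rectifiable, $R(u)$ has locally finite $\HH^{n-1}$ measure, and
$$\Delta u-f=\bigl(\sqrt{1+\theta^2}-\theta\bigr)\,\HH^{n-1}|_{R(u)}+2\theta\,\HH^{n-1}|_{\Sigma(u)}.$$
\end{propo}

The proof occupies the rest of the section.

\subsection{Relationship between the reaction measure and harmonic measure}

We call a locally Lipschitz function $v\geq0$ \emph{admissible} if
$$\Delta v=\mu+g,$$
where $\mu\geq0$ is a Radon measure carried by $\{v=0\}$, and $g\in L^2_\loc$ vanishes a.e.\ in $\{v=0\}$. Since $v\mu=0$, we have Caccioppoli's inequality
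\begin{equation}\label{eqcacc}
\int\eta^2|\nabla v|^2\leq4\int v^2|\nabla\eta|^2+2\int\eta^2|g|\,v
\end{equation}
for all test functions $\eta$. We define the mean slope of $v$ by
$$a(x,r)=\frac1r\biggl(\fint_{B(x,r)}v^2\biggr)^{1/2}.$$

\begin{lemma}\label{lemtyp}
Let $v$ be admissible. For $\mu$-a.e.\ $x$ we have $v(x)=0$, and there are $C_x,r_x>0$ such that the following statements hold.
\begin{enumerate}[\rm(a)]
\item The integral $\int_{B(x,r)}(|g|+g^2)$ is $o(\mu(B(x,r)))$ as $r\to0$, and is at most $\frac12\mu(B(x,r))$ for $r\leq r_x$.
\item $C_x^{-1}r\leq\Theta(x,r)\leq C\,a(x,2r)$ for $r\leq r_x$.
\item If $\Theta^*(x)=0$, then $v(y)=o(|y-x|)$.
\item There are radii $r_k\to0$ such that the functions
$$v_k(y)=\frac{v(x+r_ky)}{r_k\,a(x,r_k)}$$
are bounded in $L^2(B_{32})$ and converge in $L^2(B_1)$ to a nonzero function. Writing $\Delta v_k=\mu_k+g_k$, we have $\mu_k(B_{16})\leq C$ and $\|g_k\|_{L^2(B_{16})}\to0$.
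\end{enumerate}
\end{lemma}

\begin{proof}
The measure $(|g|+g^2)\,dx$ is singular with respect to $\mu$. So Lemma \ref{lemdens}(a) gives (a) and the first inequality in (b). By (a) and \eqref{eqjensen}, for small $\rho$,
$$\fint_{\partial B(x,\rho)}v\approx\int_0^\rho\Theta(x,s)\,ds.$$
For $3r/2\leq\rho\leq2r$ the right hand side is at least $c\,r\,\Theta(x,r)$, which completes (b). If $\Theta^*(x)=0$, the same formula gives $\fint_{B(x,r)}v=o(r)$. Since $v$ is nonnegative and Lipschitz, (c) follows.

By (b), $a(x,r)\geq c_xr$ for small $r$. Hence there are $r_k\to0$ with $a(x,32r_k)\leq32^2a(x,r_k)$, for otherwise $a(x,r)$ would decay like $r^2$ along a geometric sequence. This bounds $v_k$ in $L^2(B_{32})$ and, by (b), it bounds $\mu_k(B_{16})$. By (a) and (b),
$$\int_{B_{16}}g_k^2=\frac{r_k^{2-n}}{a(x,r_k)^2}\int_{B(x,16r_k)}g^2=o(1)\,\frac{r_k}{a(x,r_k)}\longrightarrow0.$$
Now \eqref{eqcacc} bounds $v_k$ in $W^{1,2}(B_8)$. A subsequence converges in $L^2(B_1)$, and the limit is nonzero because $\fint_{B_1}v_k^2=1$.
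\end{proof}

We call the points in Lemma \ref{lemtyp} \emph{typical}. When $v(x)=0$, the mean slope $a(x,r)$ is at most the local Lipschitz constant of $v$. So (b) and Lemma \ref{lemdens}(b) give
\begin{equation}\label{eqac}
\mu\ll\HH^{n-1}.
\end{equation}

\begin{lemma}\label{lemrect}
If $v$ is admissible, then the restriction of $\mu$ to $\{\Theta^*>0\}$ is rectifiable.
\end{lemma}

\begin{proof}
Let $B$ be a ball compactly contained in the domain of $v$, and let $\Omega=B\cap\{v>0\}$. Denote by $\omega^y$ the harmonic measure of $\Omega$ with pole at $y$. Take $\phi\in C_c^\infty(B)$. Then $\phi v\in W_0^{1,2}(\Omega)$ and $\Delta(\phi v)=\phi\mu+h$, where $h\in L^2$ vanishes a.e.\ outside $\Omega$.

For $\psi\in C_c^\infty(\R^n)$, the function $P\psi(y)=\int\psi\,d\omega^y$ is harmonic in $\Omega$, and $\psi-P\psi\in W_0^{1,2}(\Omega)$. Therefore
$$\int\psi\phi\,d\mu+\int_\Omega\psi h=-\int_\Omega\nabla\psi\cdot\nabla(\phi v)=-\int_\Omega\nabla(\psi-P\psi)\cdot\nabla(\phi v)=\int_\Omega(\psi-P\psi)\,h.$$
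This says that $\phi\mu=-\int_\Omega h(y)\,\omega^y\,dy$.

Let $U_j$ be the components of $\Omega$, and let $\omega_j$ be the harmonic measure of $U_j$ with some fixed pole. By Harnack's inequality, $\mu|_B\ll\sum_j2^{-j}\omega_j$. Hence $\mu$-almost all of $B$ is covered by Borel sets $E_j\subset\partial U_j$ on which $\mu$ and $\omega_j$ are mutually absolutely continuous. By \eqref{eqac}, $\omega_j|_{E_j}\ll\HH^{n-1}$. Since $\{\Theta^*>0\}$ is a countable union of sets of finite $\HH^{n-1}$ measure, Theorem \ref{teohm} shows that $\omega_j$, and so $\mu$, is rectifiable on $E_j\cap\{\Theta^*>0\}$.
\end{proof}

\subsection{The degenerate points}\label{secdeg}

Let $u$, $f$, $\chi$ satisfy (S1)--(S3). Applying Kato's inequality to $(\pm u-\delta)_+$ and letting $\delta\to0$, we see that $u_+$ and $u_-$ are admissible:
$$\Delta u_\pm=\mu^\pm\pm f\,1_{\{\pm u>0\}},\qquad\mu^\pm\geq0.$$
Thus $\Delta u-f=\mu^+-\mu^-$, and $\mu^-\leq\mu^+$ by (S1). In this subsection $\mu=\mu^++\mu^-$. The notation $\Theta$, $a$ and the word ``typical'' refer to the admissible function $|u|$, whose measure is $\mu$. We set
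$$Z=\{x\in D:\Theta^*(x)=0\}.$$

Write $T(u)=2\nabla u\otimes\nabla u-|\nabla u|^2I$. Then (S3) reads $\nabla\chi=\dv T(u)-2f\nabla u$. For the mollifications $u_\delta$ of $u$, the fields $\dv T(u_\delta)=2\Delta u_\delta\nabla u_\delta$ are bounded in $L^1_\loc$. Hence $\{\chi=1\}$ has locally finite perimeter. Let $\FF$ be its reduced boundary. It has locally finite $\HH^{n-1}$ measure, and $\{\chi=1\}$ has Lebesgue density $0$ or $1$ at $\HH^{n-1}$-a.e.\ point outside $\FF$ \cite[Theorems 3.59 and 3.61]{AFP}.

By Lemma \ref{lemtyp}(d) applied to $u_+$, the set $\{u>0\}$ has positive upper Lebesgue density at $\mu^+$-a.e.\ point. The same holds $\mu$-a.e., because $\mu\leq2\mu^+$. Using (S2) and \eqref{eqac} we conclude that
\begin{equation}\label{eqdens1}
\{\chi=1\}\text{ has Lebesgue density $1$ at $\mu$-a.e.\ point of }D\setminus\FF.
\end{equation}
By Lemma \ref{lemdens}(b), $\mu(Z\cap\FF)=0$. So \eqref{eqdens1} applies at $\mu$-a.e.\ point of $Z$.

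\begin{lemma}\label{lemweiss}
For $\mu$-a.e.\ $x\in Z$ we have $a(x,r)\to0$ as $r\to0$, and there are $C_x,r_x>0$ such that
\begin{equation}\label{eqmono}
a(x,s)\leq C_x\,a(x,r)\qquad\text{for }0<s\leq r\leq r_x.
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in Z$ be a typical point at which $\{\chi=1\}$ has density $1$. We assume $x=0$ and drop it from the notation. All radii below are small. By Lemma \ref{lemtyp}(c), $u(y)=o(|y|)$, so $a(r)\to0$. Put $m(r)=\sup_{s\leq r}a(s)$, which is bounded. By Lemma \ref{lemtyp}(a),(b),
\begin{equation}\label{eqf2}
\int_{B_s}f^2\leq C\,s^{n-1}m(2s).
\end{equation}
Following Weiss, define
$$H(r)=\frac1{r^{n+1}}\int_{\partial B_r}u^2,\qquad W(r)=\frac1{r^n}\int_{B_r}\bigl(|\nabla u|^2+\chi\bigr)-H(r).$$
These functions are locally absolutely continuous for $r>0$. We have $H(r)\to0$ as $r\to0$, and also $\fint_{B_r}|\nabla u|^2\to0$ by \eqref{eqcacc} and Lemma \ref{lemtyp}(a). Hence $W(0+)=|B_1|$.

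Use (S3) with fields $\xi$ that approximate $y\,1_{B_r}(y)$. For a.e.\ $r$ this gives
$$r\int_{\partial B_r}\bigl(|\nabla u|^2+\chi\bigr)-n\int_{B_r}\bigl(|\nabla u|^2+\chi\bigr)=2r\int_{\partial B_r}(\partial_ru)^2-2\int_{B_r}|\nabla u|^2-2\int_{B_r}f\,y\cdot\nabla u.$$
Since $u\mu^\pm=0$, we also have
\begin{equation}\label{eqparts}
\int_{\partial B_r}u\,\partial_ru=\int_{B_r}|\nabla u|^2+\int_{B_r}fu.
\end{equation}
With $q=y\cdot\nabla u-u$, these two identities yield
$$W'(r)=\frac2{r^{n+2}}\int_{\partial B_r}q^2-\frac2{r^{n+1}}\int_{B_r}fq.$$
Let $k(y)=\int_{|y|}^rs^{-n-1}\,ds$. Since $q=O(|y|)$ and $\int_{B_s}|f|=O(s^{n-1/2})$ by \eqref{eqf2}, the integral $\int_{B_r}|fq|\,k$ is finite. So we can integrate from $0$ to $r$ and apply Young's inequality:
$$W(r)-|B_1|\geq2\int_{B_r}\frac{q^2}{|y|^{n+2}}-2\int_{B_r}|fq|\,k\geq-\int_{B_r}f^2\,|y|^{n+2}k^2.$$
Now $|y|^{n+2}k(y)^2\leq|y|^2k(y)\leq\int_{|y|}^rs^{1-n}\,ds$. By Fubini's theorem and \eqref{eqf2},
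\begin{equation}\label{eqW}
W(r)-|B_1|\geq-\int_0^rs^{1-n}\int_{B_s}f^2\,dy\,ds\geq-C\,r\,m(2r).
\end{equation}

Fix $r$ and write $m=m(r)$. For a.e.\ $\rho\leq r/2$, \eqref{eqparts} gives
$$\frac\rho2\,H'(\rho)=W(\rho)-\frac1{\rho^n}\int_{B_\rho}\chi+\frac1{\rho^n}\int_{B_\rho}fu\geq-C\rho\,m-C\rho^{1/2}m^{3/2}.$$
Here we used $\chi\leq1$ and \eqref{eqW} for the first two terms, and the Cauchy--Schwarz inequality and \eqref{eqf2} for the last one. Hence, for $s\leq r/4\leq\rho\leq r/2$,
$$H(s)\leq H(\rho)+C\bigl(r\,m+r^{1/2}m^{3/2}\bigr).$$
The average of $H(\rho)$ over $[r/4,r/2]$ is at most $Ca(r)^2$. Also, $a(s)^2\leq C\sup_{s'\leq s}H(s')$, and $a(s)\leq Ca(r)$ when $r/4\leq s\leq r$. Therefore
$$m^2\leq C\bigl(a(r)^2+r\,m+r^{1/2}m^{3/2}\bigr).$$
By Lemma \ref{lemtyp}(b), $r\leq C_x\,a(r)$. Young's inequality now gives $m\leq C_x\,a(r)$, which is \eqref{eqmono}.
\end{proof}

\subsection{The key lemma}

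In this subsection and the next one, $v$ is an arbitrary admissible function. We regularize it at a scale comparable to the distance to a set of degenerate points. If the scale were constant, the gradient of the regularization would be a smoothly truncated Riesz transform of $\Delta v$, up to a harmonic term. The gradient bound in \eqref{eqV} below then resembles the estimate of \cite{HMMTV}.

\begin{lemma}[Key lemma]\label{lemkey}
Let $v$ be admissible in $B_{16}$, and let $F\subset\overline{B_4}$ be compact, with $0\in F$. Assume that $a(x,s)\leq A$ for $x\in F$ and $0<s\leq6$, and that $a(x,s)\to0$ as $s\to0$ uniformly on $F$. Set
$$\tau=\mu(B_3\setminus F)+\int_{B_3}|g|.$$
Then for every $\delta>0$ there is a nonnegative function $V\in C^\infty(B_2)$ such that
$$|\nabla V|\leq CA,\qquad V(0)\leq\delta,\qquad\|V-v\|_{L^1(B_2)}\leq C\tau+\delta,$$
and
\begin{equation}\label{eqE}
\mathcal E(V):=\int_{B_2}\bigl(V+|\nabla V|^2+V|\Delta V|\bigr)\,|\Delta V|\leq C(1+A)^2\,\tau+\delta.
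\end{equation}
\end{lemma}

\begin{proof}
Let $d=\dist(\cdot,F)$ and $0<\kappa<1$. Take a smooth function $\ell$ on $\R^n$ with
$$c\,(d+\kappa)\leq\ell\leq\tfrac14(d+\kappa),\qquad|\nabla\ell|\leq C,\qquad|\nabla^2\ell|\leq C/\ell.$$
A small multiple of the regularized distance from $(y,\kappa)$ to $F\times\{0\}$ in $\R^{n+1}$ will do \cite[Chapter VI, Theorem 2]{St}. Let $\varphi\in C_c^\infty(B_{1/2})$ be radial and nonnegative, with integral $1$. For $y\in B_2$ define
$$V(y)=\int K(y,z)\,v(z)\,dz,\qquad K(y,z)=\frac1{\ell(y)^n}\,\varphi\Bigl(\frac{y-z}{\ell(y)}\Bigr).$$
Write $B^y=B(y,\ell(y))$. This ball is contained in $B_3$, because $d(y)\leq|y|$. For $z\in B^y$ we have $d(z)+\kappa\approx\ell(y)$. If $d(y)>\kappa$, then $B^y$ does not meet $F$.

Let $\hat y\in F$ be a point nearest to $y$, and put $b(y)=a(\hat y,2(d(y)+\kappa))$. Then $b\leq A$ and $\fint_{B^y}v\leq C\ell(y)\,b(y)$. Since $|\nabla_y^jK|\leq C\ell^{-n-j}$ for $j\leq2$, we obtain
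\begin{equation}\label{eqV}
V\leq C\ell\,b,\qquad|\nabla V|\leq C\,b,\qquad|\Delta V|\leq C\,b/\ell.
\end{equation}
In particular, $|\nabla V|\leq CA$ and $V(0)\leq CA\kappa$.

Next we claim that
\begin{equation}\label{eqlap}
|\Delta V(y)|\leq C\,\ell(y)^{-n}\,|\Delta v|(B^y).
\end{equation}
Fix $y$ and write $v=h+p$ in $B^y$, where $h$ is harmonic and $p$ is the Green potential of $-\Delta v$ in $B^y$. Then $\|p\|_{L^1(B^y)}\leq C\ell(y)^2|\Delta v|(B^y)$. For $y'$ close to $y$, the kernel $K(y',\cdot)$ is supported in $B^y$, and $\int K(y',z)h(z)\,dz=h(y')$ by the mean value property. Thus $\Delta V(y)=\int\Delta_yK(y,z)\,p(z)\,dz$, and \eqref{eqlap} follows.

By \eqref{eqlap} and Fubini's theorem,
$$\int_{B_2\cap\{d>\kappa\}}|\Delta V|\leq C\tau,\qquad\int_{B_2}|\Delta V|\leq C\,|\Delta v|(B_3).$$
By \eqref{eqV}, the factor in parentheses in \eqref{eqE} is at most $C(b+b^2)$. On $\{d\leq\kappa\}$ we have $b\leq b_\kappa:=\sup\{a(x,s):x\in F,\ s\leq4\kappa\}$, and $b_\kappa\to0$ as $\kappa\to0$. Hence
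$$\mathcal E(V)\leq C(A+A^2)\,\tau+C(b_\kappa+b_\kappa^2)\,|\Delta v|(B_3).$$

Finally, \eqref{eqjensen} gives
$$|V(y)-v(y)|\leq C\,\ell(y)\int_{B^y}|y-z|^{1-n}\,d|\Delta v|(z).$$
Integrating in $y$, we get
$$\|V-v\|_{L^1(B_2)}\leq C\int_{B_3}(d+\kappa)^2\,d|\Delta v|\leq C\tau+C\kappa^2\mu(B_3).$$
The lemma follows by taking $\kappa$ small enough.
\end{proof}

\subsection{The degenerate points carry no mass}

The next lemma shows that $\mathcal E(V)$ cannot be small when $V$ has a zero, unless $V$ itself is small.

\begin{lemma}\label{lemrigid}
Let $V_k\in C^\infty(B_2)$ be nonnegative, with $|\nabla V_k|\leq L$, $V_k(0)\to0$ and $\mathcal E(V_k)\to0$. Then $V_k\to0$ uniformly in $B_1$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, we may assume that $V_k\to U$ uniformly, and we have to show that $U=0$ in $B_1$. The function $U$ is nonnegative and $L$-Lipschitz, and $U(0)=0$. It is harmonic in $\{U>0\}$, since $\int V_k|\Delta V_k|\to0$.

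We first prove that, whenever $\overline{B(z,2r)}\subset B_2$ and $\lambda>0$,
\begin{equation}\label{eqlevel}
\int_{B(z,r)\cap\{U<\lambda\}}|\nabla U|^4\leq CL^2\lambda^2r^{n-2}.
\end{equation}
Let $0\leq\eta\leq1$ be a standard cutoff function supported in $B(z,2r)$ and equal to $1$ on $B(z,r)$. Write $V=V_k$ and $w=|\nabla V|^2$. Let $\gamma(s)=\lambda s/(s+\lambda)$. For $s\geq0$,
$$0\leq\gamma\leq\min(s,\lambda),\qquad0<\gamma'\leq1,\qquad\gamma''<0,\qquad(\gamma')^2\leq\tfrac\lambda2\,|\gamma''|,$$
and $|\gamma''|\geq1/(4\lambda)$ on $[0,\lambda]$. Below, $\gamma$ and its derivatives are evaluated at $V$.

Since $\Delta w\geq2\nabla V\cdot\nabla\Delta V$, an integration by parts gives
$$\int\eta^2\gamma\,\Delta w\geq-2\int\Delta V\,\bigl(\eta^2\gamma\,\Delta V+\eta^2\gamma'w+2\eta\gamma\,\nabla\eta\cdot\nabla V\bigr)\geq-C(r,L)\,\mathcal E(V).$$
On the other hand, moving the Laplacian onto $\eta^2\gamma(V)$,
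$$\int\eta^2\gamma\,\Delta w=\int w\,\bigl(\eta^2\gamma''w+\eta^2\gamma'\Delta V+4\eta\gamma'\,\nabla\eta\cdot\nabla V+\gamma\,\Delta(\eta^2)\bigr).$$
The second term on the right is at most $\mathcal E(V)$. For the third one we use
$$4\eta\gamma'\,|\nabla\eta|\,w^{3/2}\leq\tfrac12\,\eta^2|\gamma''|\,w^2+4\lambda\,|\nabla\eta|^2w.$$
Altogether,
$$\frac1{8\lambda}\int_{\{V\leq\lambda\}}\eta^2w^2\leq\frac12\int\eta^2|\gamma''|\,w^2\leq\lambda\int w\,\bigl(4|\nabla\eta|^2+|\Delta(\eta^2)|\bigr)+C(r,L)\,\mathcal E(V).$$
Let $k\to\infty$. Weak lower semicontinuity on compact subsets of the open set $\{U<\lambda\}$ gives \eqref{eqlevel}.

Suppose now that $U(p)>0$ for some $p\in B_1$. Let $B=B(p,\rho)$ be the largest ball centered at $p$ in which $U>0$. Then $\rho\leq|p|$, so $\overline B\subset B_2$, and $U(z)=0$ for some $z\in\partial B$. Put $e=(p-z)/\rho$. We recall the well known argument showing that $U$ is asymptotically linear at $z$ (compare \cite[Lemma 11.17]{CS}). For small $s>0$ we have $c_0s\leq U(z+se)\leq Ls$ with some $c_0>0$, by Harnack's inequality in $B$. The upper bound, the Poisson formula in $B$ and Fatou's lemma give
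$$\int_{\partial B}\frac{U(y)}{|y-z|^n}\,d\HH^{n-1}(y)<\infty.$$
Hence $r^{-n}\int_{\partial B\cap B(z,Mr)}U\to0$ as $r\to0$, for every $M>0$.

Let $U_0$ be a subsequential limit of $U(z+r\,\cdot)/r$ as $r\to0$. By the above, $U_0$ vanishes on $e^\perp$. It is Lipschitz, and harmonic in $\{y\cdot e>0\}$. By reflection and Liouville's theorem, $U_0(y)=\alpha\,y\cdot e$ in this half-space, with $\alpha\geq c_0$. Inequality \eqref{eqlevel} is invariant under this rescaling, and it passes to the limit as before. So, for all small $\lambda$,
$$c\,\alpha^3\lambda\leq\int_{B_1\cap\{U_0<\lambda\}}|\nabla U_0|^4\leq CL^2\lambda^2.$$
This is impossible.
\end{proof}

\begin{lemma}\label{lemnull}
Let $v$ be admissible. Let $Y$ be the set of points $x$ such that $a(x,r)\to0$ as $r\to0$ and \eqref{eqmono} holds for some $C_x,r_x>0$. Then $\mu(Y)=0$.
\end{lemma}

\begin{proof}
Suppose not. By Egorov's theorem there is a compact set $F\subset Y$, with $\mu(F)>0$, on which $a(x,r)\to0$ uniformly and \eqref{eqmono} holds with fixed constants $A_0$ and $r_0$. Choose a typical point $x_0\in F$ such that
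$$\mu(B(x_0,r)\setminus F)=o\bigl(\mu(B(x_0,r))\bigr).$$
Let $r_k$, $v_k$, $\mu_k$, $g_k$ be given by Lemma \ref{lemtyp}(d) at $x_0$. Let $a_k$ be the mean slope of $v_k$, and set $F_k=\overline{B_4}\cap r_k^{-1}(F-x_0)$.

For large $k$, $x\in F_k$ and $s\leq6$, \eqref{eqmono} gives
$$a_k(x,s)\leq A_0\,a_k(x,6)\leq CA_0\,\|v_k\|_{L^2(B_{10})}\leq A,$$
with $A$ independent of $k$. For each fixed $k$, $a_k(x,s)\to0$ uniformly on $F_k$ as $s\to0$. Further,
$$\tau_k=\mu_k(B_3\setminus F_k)+\int_{B_3}|g_k|\longrightarrow0.$$
Apply the Key lemma to $v_k$ and $F_k$, with $\delta=1/k$. The resulting functions $V_k$ satisfy the hypotheses of Lemma \ref{lemrigid}, so they tend to zero in $B_1$. But $\|V_k-v_k\|_{L^1(B_1)}\to0$, and $v_k$ has a nonzero limit in $L^2(B_1)$. This is a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{propfix}}

We return to the notation of Section \ref{secdeg}. By Lemmas \ref{lemweiss} and \ref{lemnull}, $\mu(Z)=0$. So $\mu$ is rectifiable, by Lemma \ref{lemrect}. It remains to compute its density.

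Write $\mu^\pm=\theta^\pm\HH^{n-1}|_\Gamma$, where $\Gamma$ is countably rectifiable and $\theta^+>0$ on $\Gamma$. At $\mu$-a.e.\ $x$ the following hold.
\begin{itemize}
\item $u(x)=0$ and $\int_{B(x,r)}|f|=o(r^{n-1})$.
\item For some unit vector $e$, the measures $r^{1-n}\mu^\pm(x+r\,\cdot)$ converge weakly to $\theta^\pm\HH^{n-1}|_{e^\perp}$ as $r\to0$, where $\theta^\pm=\theta^\pm(x)$ \cite[Theorem 2.83]{AFP}.
\item $\chi(x+r\,\cdot)\to\bar\chi$ in $L^1_\loc$. Here $\bar\chi\equiv1$ if $x\notin\FF$, by \eqref{eqdens1}. If $x\in\FF$, then $\bar\chi=1_{\{y\cdot\nu>0\}}$, where $\nu$ is the inner normal.
\end{itemize}

Fix such a point, and let $\bar u$ be a subsequential limit of $u(x+r\,\cdot)/r$. The functions $\bar u_\pm-\frac12\theta^\pm|y\cdot e|$ are harmonic and Lipschitz and vanish at $0$, so they are linear. They are nonnegative on $e^\perp$, so they are multiples of $y\cdot e$. Since $\theta^+>0$, after replacing $e$ by $-e$ if necessary we have
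$$\bar u(y)=\alpha\,(y\cdot e)_++\alpha'\,(y\cdot e)_-,\qquad\alpha>0,\quad\alpha'\in\R,$$
with $\theta^+=\alpha+\alpha'_+$ and $\theta^-=\alpha'_-$.

By \eqref{eqstrong}, the gradients of the rescaled functions converge in $L^2_\loc$. So $\bar u$ and $\bar\chi$ satisfy (S2), and also (S3) with $f=0$. The latter reads
$$\nabla\bar\chi=\dv T(\bar u)=\bigl(\alpha^2-(\alpha')^2\bigr)\,e\,\HH^{n-1}|_{e^\perp}.$$
There are two cases.
\begin{itemize}
\item If $x\notin\FF$, then $\alpha^2=(\alpha')^2$, and $\alpha'\geq0$ by (S2). Thus $\theta^-=0$ and $\bar u=\frac12\theta^+|y\cdot e|$.
\item If $x\in\FF$, then (S2) forces $e=\nu$ and $\alpha'\leq0$, and we have $\alpha^2-(\alpha')^2=1$. Thus $\alpha'=-\theta^-$ and $\alpha=\theta^+=\sqrt{1+(\theta^-)^2}$.
\end{itemize}
In both cases $\bar u$ does not depend on the subsequence. In the first case $x\in\Sigma(u)$ and $\theta^+-\theta^-=2\theta$. In the second case $x\in R(u)$ and $\theta^+-\theta^-=\sqrt{1+\theta^2}-\theta$.

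Conversely, let $x\in R(u)\cup\Sigma(u)$ satisfy $\int_{B(x,r)}|f|=o(r^{n-1})$. By Lemma \ref{lemdens}(c), this excludes only an $\HH^{n-1}$-null set. The rescalings of $\Delta|u|$ at $x$ converge to a nonzero measure, so $\Theta^*(x)>0$. Hence $\HH^{n-1}\ll\mu$ on $R(u)\cup\Sigma(u)$, by Lemma \ref{lemdens}(b). It follows that, up to $\HH^{n-1}$-null sets, $R(u)=\Gamma\cap\FF$ and $\Sigma(u)=\Gamma\setminus\FF$. Since $\Delta u-f=(\theta^+-\theta^-)\HH^{n-1}|_\Gamma$, the proposition is proved. \qed

\section{The proof of Theorem \ref{teo1} for a time-dependent limit}

We first check that almost every time slice satisfies (S1)--(S3). The compactness argument is essentially that of \cite{CLW1} and \cite{We}. We include it in order to cover local solutions of either sign.

\begin{lemma}\label{lemslice}
Let $u$ be a limit solution in $D\times I$, where $I$ is an open interval. Then $\partial_tu\in L^2_\loc$, and there is $\chi:D\times I\to\{0,1\}$ such that, for a.e.\ $t$, the functions $u(\cdot,t)$, $f=\partial_tu(\cdot,t)$ and $\chi(\cdot,t)$ satisfy {\rm(S1)--(S3)}.
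\end{lemma}

\begin{proof}
Let $u_j\to u$ be solutions of \eqref{eqflame} with parameters $\ve_j\to0$. Put
$$\beta_j=\beta_{\ve_j}(u_j),\qquad\chi_j=2\int_0^{u_j}\beta_{\ve_j}(s)\,ds\in[0,1].$$
All bounds below are local and uniform in $j$. By Theorem \ref{teolip}, $\nabla u_j$ is bounded. Testing \eqref{eqflame} shows that $\beta_j\geq0$ is bounded in $L^1$. Multiplying \eqref{eqflame} by $\partial_tu_j$ and by $\nabla u_j$, we obtain
\begin{align}
\partial_t\bigl(|\nabla u_j|^2+\chi_j\bigr)&=2\dv(\partial_tu_j\,\nabla u_j)-2(\partial_tu_j)^2,\label{eqen}\\
\dv T(u_j)-\nabla\chi_j&=2\,\partial_tu_j\,\nabla u_j.\label{eqmom}
\end{align}
Testing \eqref{eqen} against the square of a cutoff function and using Young's inequality, we find that $\partial_tu_j$ is bounded in $L^2$. So $\partial_tu_j\rightharpoonup\partial_tu$ in $L^2_\loc$, and $\Delta u_j$ is bounded in $L^1$. Integrating \eqref{eqstrong} in time, we get $\nabla u_j\to\nabla u$ in $L^2_\loc$.

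We claim that $\{\chi_j\}$ is precompact in $L^1_\loc$. Let $\varphi_\delta$ be a mollifier in the space variable. Since $\nabla\chi_j=2\beta_j\nabla u_j$ is bounded in $L^1$, the difference $\chi_j-\chi_j*\varphi_\delta$ is $O(\delta)$ in $L^1$, uniformly in $j$. For fixed $\delta$, \eqref{eqen} shows that $(|\nabla u_j|^2+\chi_j)*\varphi_\delta$ is bounded in $W^{1,1}$ in space and time, while $|\nabla u_j|^2*\varphi_\delta$ converges in $L^1_\loc$. This proves the claim. Passing to a subsequence, $\chi_j\to\chi$ in $L^1_\loc$.

For $0<\kappa<1/2$, we have $\beta_j\geq c(\kappa,\beta)/\ve_j$ on $\{\kappa\leq\chi_j\leq1-\kappa\}$. So the measure of this set tends to zero locally, and $\chi$ takes only the values $0$ and $1$. On a compact subset of $\{u>0\}$ we eventually have $\chi_j=1$ and $\beta_j=0$. On a compact subset of $\{u<0\}$ we eventually have $\chi_j=0$ and $\beta_j=0$. Thus (S2) holds, and $u$ is caloric in $\{u\neq0\}$. Also, $\Delta u-\partial_tu\geq0$. Since $u\in W^{1,2}_\loc(D\times I)$, we have $\partial_tu=0$ a.e.\ in $\{u=0\}$.

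Finally, \eqref{eqmom} passes to the limit, because $\nabla u_j$ and $\chi_j$ converge strongly and $\partial_tu_j$ converges weakly. We test the limit equation and the inequality $\Delta u\geq\partial_tu$ against products of a function of $x$ and a function of $t$, taking the former from a countable dense family. This gives (S1) and (S3) for a.e.\ $t$.
\end{proof}

We can now complete the proof of Theorem \ref{teo1}. The statement is local, so we may assume that $\DD=D\times I$. Lemma \ref{lemslice} and Proposition \ref{propfix} give all the assertions except the last one.

To prove the last one, let $Q_r(x,t)=B(x,r)\times(t-r^2,t+r^2)$, and let $N$ be the set of points $(x,t)$ such that
$$\limsup_{r\to0}\frac1{r^n}\int_{Q_r(x,t)}(\partial_tu)^2>0.$$
Since $\partial_tu\in L^2_\loc$, Vitali's covering lemma shows that $N$ has $\sigma$-finite $n$-dimensional parabolic Hausdorff measure. So $N$ can be covered by cylinders $Q_{r_i}$ with $\sum_ir_i^{n+1}$ as small as we wish. Each of these cylinders has duration $2r_i^2$ and contributes at most $Cr_i^{n-1}$ to the Hausdorff content of a time slice. Therefore $\HH^{n-1}(\{x:(x,t)\in N\})=0$ for a.e.\ $t$.

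Let $x\in R_t\cup\Sigma_t$ with $(x,t)\notin N$. By Theorem \ref{teolip}, the functions
$$u_r(y,s)=\frac{u(x+ry,t+r^2s)}r$$
are locally bounded and equicontinuous. Since $(x,t)\notin N$, we have $\partial_su_r\to0$ in $L^2_\loc$ as $r\to0$. So every subsequential limit is independent of $s$. At $s=0$ it equals the profile in \eqref{eqR} or \eqref{eqS}. Hence $u_r$ converges locally uniformly to that profile, and the theorem follows. \qed

\begin{thebibliography}{AHM$^3$TV}

\bibitem[AC]{AC} H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[AW]{AW} J. Andersson and G.~S. Weiss, \emph{A parabolic free boundary problem with Bernoulli type condition on the free boundary}, J. Reine Angew. Math. 627 (2009), 213--235.

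\bibitem[Az]{Az} J. Azzam, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, Potential Anal. 53 (2020), 1025--1041.

\bibitem[AHM$^3$TV]{AHM3TV} J. Azzam, S. Hofmann, J.~M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016), 703--728.

\bibitem[BCN]{BCN} H. Berestycki, L.~A. Caffarelli and L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and partial differential equations, Dekker, 1990, 567--619.

\bibitem[Ca]{Ca} L.~A. Caffarelli, \emph{Uniform Lipschitz regularity of a singular perturbation problem}, Differential Integral Equations 8 (1995), 1585--1590.

\bibitem[CLW1]{CLW1} L.~A. Caffarelli, C. Lederman and N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997), 453--489.

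\bibitem[CLW2]{CLW2} L.~A. Caffarelli, C. Lederman and N. Wolanski, \emph{Pointwise and viscosity solutions for the limit of a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997), 719--740.

\bibitem[CS]{CS} L.~A. Caffarelli and S. Salsa, \emph{A geometric approach to free boundary problems}, Grad. Stud. Math. 68, Amer. Math. Soc., 2005.

\bibitem[CV]{CV} L.~A. Caffarelli and J.~L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. 347 (1995), 411--441.

\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J.~M. Martell and K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE 10 (2017), 513--558.

\bibitem[HMMTV]{HMMTV} S. Hofmann, J.~M. Martell, S. Mayboroda, X. Tolsa and A. Volberg, \emph{Absolute continuity between the surface measure and harmonic measure implies rectifiability}, arXiv:1507.04409.

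\bibitem[KW]{KW} D. Kriventsov and G.~S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, arXiv:2306.10131.

\bibitem[LV]{LV} J.~L. Lewis and A. Vogel, \emph{Symmetry theorems and uniform rectifiability}, Bound. Value Probl. (2007), Art. ID 30190.

\bibitem[LT]{LT} L. Lloret and X. Tolsa, \emph{Failure of almost monotonicity of harmonic measure density ratios at points of vanishing codimension-one density}, arXiv:2608.17838.

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014), 517--532.

\bibitem[St]{St} E.~M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

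\bibitem[We]{We} G.~S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003), 311--340.

\bibitem[Wo1]{Wo1} T.~H. Wolff, \emph{Plane harmonic measures live on sets of $\sigma$-finite length}, Ark. Mat. 31 (1993), 137--172.

\bibitem[Wo2]{Wo2} T.~H. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton University Press, 1995, 321--384.

\end{thebibliography}

\end{document}
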